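\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\cper}{\overline{\mathrm{Per}(f)}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title[Stable manifolds of generic area-preserving maps]{Stable Manifolds of Generic Area-Preserving Surface Diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of both parts of Xia's theorem on the density of stable manifolds for $C^r$ generic area-preserving surface diffeomorphisms, $1\le r\le\infty$. The new step is an area estimate, which shows that a stable manifold carrying a homoclinic point generically lies in the closure of the periodic points. The proof uses no Floer theory, no Conley index and no result on periodic points in the frontier of an invariant domain.
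\end{abstract}

\maketitle

\section{Introduction and statement of the theorem}

Let $M$ be a compact connected orientable surface without boundary, and let $\mu$ be a smooth area form. We write $\Diff^r_\mu(M)$ for the space of $C^r$ diffeomorphisms preserving this form, and $\mathrm{Per}(f)$ for the set of periodic points of $f$. A hyperbolic periodic point $p$ is called a {\em saddle}. Its four {\em branches} are the halves into which $p$ cuts $W^s(p)$ and $W^u(p)$, and its {\em homoclinic points} are the points of $W^s(p)\cap W^u(p)$ other than $p$. We put $K_p=\overline{W^s(p)}$.

The following properties hold for all $f$ in a residual set $\G\subset\Diff^\infty_\mu(M)$.

\begin{itemize}
\item[G1] The fixed points of every $f^n$, $n\ge1$, are non-degenerate, and stable and unstable manifolds meet transversally (Robinson \cite{Robinson70}).

\item[G2] Each elliptic periodic point has arbitrarily small closed disk neighborhoods which are invariant under its return map and have minimal dynamics on the boundary (Moser, see \cite{SM71}). It is also a limit of saddles (Zehnder \cite{Zehnder73}).

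\item[G3] Every branch of a saddle $p$ has closure $K_p$ (Mather \cite{Mather81}).

\item[G4] If a compact set $B$ is disjoint from $\cper$, then no map close enough to $f$ has a periodic or a homoclinic point in $B$.
\end{itemize}

Property G4 comes from the usual category argument. For each $U$ in a countable basis of $M$, let $\mathcal O_U$ be the open set of maps with a non-degenerate periodic point in $U$, and discard the nowhere dense set $\partial\mathcal O_U$. If a remaining $f$ has no periodic point in $U$, then $f\notin\overline{\mathcal O_U}$. On the other hand, any map with a periodic or homoclinic point in $U$ belongs to $\overline{\mathcal O_U}$. Indeed, a small local rotation makes the point non-degenerate or transversal, and a transversal homoclinic point is a limit of saddles \cite{Smale65}. Covering $B$ by finitely many $U$ gives G4.

We prove the following theorem, which is the main statement of Xia \cite{Xia06}.

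\begin{thm}\label{main}
For each $r=1,2,\ldots,\infty$ there is a residual subset of $\Diff^r_\mu(M)$ whose elements $f$ have these two properties.
\begin{itemize}
\item[(a)] The stable manifolds of the saddles of $f$ have dense union in $M$, and so do the unstable manifolds.
\item[(b)] If a connected open set $U$ without periodic points meets $W^s(p)$ for a saddle $p$, then $W^s(p)$ is dense in $U$.
\end{itemize}
\end{thm}

On the sphere, (a) is due to Franks \& Le Calvez \cite{FL03}. The argument of \cite{Xia06} for other surfaces needs the absence of periodic points from the frontier of certain invariant domains. This difficult fact was established later by Koropecki, Le Calvez \& Nassiri, who thereby completed the proof of (a), but not of (b); see Theorem 8.10 of \cite{KLN15} and the remark after it. The argument for (b) in \cite{Xia06} rests on a Conley index result of \cite{FL03}. It also assumes that orbits approaching a circle of prime ends approach each of its points, which an irrational rotation number alone does not guarantee. The only complete proof of (b) that we know deduces it from the $C^\infty$ closing lemma of Cristofaro-Gardiner, Prasad \& Zhang \cite{CPZ21} and Edtmair \& Hutchings \cite{EH21}. That result depends on periodic Floer homology and Seiberg--Witten theory.

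Our proof needs none of these results, and everything it quotes was known by 1991. For (a) we keep the Lefschetz count and the twist perturbation of \cite{FL03,Xia06}, but apply them directly to prime end compactifications, so that the frontier never has to be examined. For (b) there are two cases. A saddle with a homoclinic point has $K_p\subset\cper$ (Lemma \ref{closing}). A saddle without one uses up a handle of the surface (Lemma \ref{handle}). An induction on the genus then finishes the proof.

Lemma \ref{closing} has, to our knowledge, not been proved before without Floer theory. The idea of perturbing by a non-negative Hamiltonian is that of Irie \cite{Irie15} and Asaoka \& Irie \cite{AI16}. The role of the small spectral gaps of \cite{EH21} is played here by a disk of small area, bounded by stable and unstable arcs.

\section{Prime ends of regular domains}

Let $f\in\G$. A continuum will always have more than one point. A {\em regular domain} is a non-empty connected open set, periodic under $f$, whose complement is a finite union of continua. The surface $M$ is an example. If finitely many periodic continua are removed from a regular domain, then each remaining component is a regular domain; it is periodic because the area is finite.

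The prime end compactification $\hat V$ of a regular domain $V$ is a compact surface with interior $V$, and any iterate of $f$ preserving $V$ extends to a homeomorphism of $\hat V$ \cite{Mather81,Mather82}. We use the same letter for the extension.

\begin{thm}[Mather \cite{Mather81}]\label{mather}
For $f\in\G$ and any regular domain $V$, this extension has no periodic point on $\partial\hat V$.
\end{thm}

This statement concerns the circles of prime ends only, and says nothing of the frontier $\partial V\subset M$. Both it and G3 can also be found in \cite[Theorem 1.3]{OC22}.

\section{Maps on the annulus and on the torus}

Consider the homeomorphisms of $\R/\Z\times[0,1]$ that are isotopic to the identity and preserve a given probability measure of full support. The {\em mean rotation number} of such a map is the integral of the horizontal displacement of a lift. It is defined modulo $1$ and is additive under composition.

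\begin{thm}[Franks \cite{Franks88}]\label{franks}
If the mean rotation number of such a map $F$ lies in $\frac1n\Z$, then $F^n$ has a fixed point.
\end{thm}

The torus is treated as in \cite{Xia06}.

\begin{lem}\label{torus}
If $M=\T^2$, every $f\in\G$ has a periodic point.
\end{lem}

\noindent{\em Proof}: Suppose not. By G4, no nearby map has one. The Lefschetz formula shows that $f$ has trace $2$ on $H_1(\T^2)$. So in suitable coordinates $\mu$ is constant and $f$ is isotopic to $\tau(x,y)=(x+ky,y)$ for some $k\in\Z$. Then $f=\rho\tau\Phi$, where $\rho$ is a translation and $\Phi$ is Hamiltonian. Replace $\rho$ by a nearby rational translation. The new map $g$ has an iterate of the form $g^n=\tau^n\Psi$, with $\Psi$ Hamiltonian. If $k=0$, it has a fixed point, as does every Hamiltonian map of $\T^2$ (Conley \& Zehnder \cite{CZ83}).

If $k\ne0$, lift the Hamiltonian of $\Psi$ to $\R/\Z\times\R$. Multiply it by a cut-off function of $y$, with slope at most $1$ and equal to $1$ for $|y|\le Y$. The resulting isotopy moves points of the universal cover by at most a constant $c$ independent of $Y$. Let $\Psi'$ be its time-one map. By the Poincar\'e--Birkhoff theorem, the natural lift of $\tau^n\Psi'$ to $\R^2$ has a fixed point, and this point has $|nky|\le c$. For $Y>2c$ it projects to a fixed point of $g^n$. Both cases contradict G4. \qed

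\section{Density of stable manifolds}

We prove (a) in a relative form, which will also be needed for (b).

\begin{lem}\label{dense}
Let $f\in\G$ and let $V$ be a regular domain. The stable manifolds of the saddles lying in $V$ have dense union in $V$.
\end{lem}

\noindent{\em Proof}: Suppose that a non-empty open subset of $V$ meets none of them. It contains no saddle, hence by G2 no periodic point. Take an open disk $U$ with closure in this set, and disjoint from the closed nowhere dense set $\bigcup_i f^i(\partial V)$. Let $A$ be the component of $\bigcup_{i\in\Z}f^i(U)$ containing $U$, let $m$ be its least period, and put $F=f^m$. Then $A=\bigcup_jF^j(U)$ lies in $V$ and misses $\cper$. Replacing $V$ by the component of $\bigcap_jF^j(V)$ containing $A$, we may assume $F(V)=V$.

Each periodic point $q\in V$ lies in a periodic continuum disjoint from $A$: take $K_q$ if $q$ is a saddle, and a small disk from G2 otherwise. Remove from $V$ these continua and their $F$-iterates, for the finitely many $q$ of $F$-period at most $n$. Let $V_n$ be the remaining component that contains $A$. The $V_n$ are decreasing $F$-invariant regular domains. By Theorem \ref{mather},
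\begin{equation}\label{nofix}
F^j\text{ has no fixed point in }\hat V_n\text{ for }1\le j\le n.
\end{equation}

{\em Step 1. The Lefschetz count.} The genus of $V_n$ has a constant value $\gamma$ for $n\ge n_0$. Collapse each boundary circle of $\hat V_{n_0}$ to a point. This gives a closed surface $S$ of genus $\gamma$ on which $F$ acts. For $n\ge n_0$ the subset $V_n\subset S$ has full genus, so the complement of a compact core of $V_n$ is a union of disks, one for each circle of $\partial\hat V_n$. Each disk contains exactly one component of $S\setminus V_n$, which we call a {\em hole}.

Let $b_n(j)$ be the number of holes fixed by $F^j$. By the exact sequence of the pair $(S,V_n)$, it is the difference of the Lefschetz numbers of $F^j$ on $S$ and on $\hat V_n$. So (\ref{nofix}) gives
\begin{equation}\label{count}
b_n(j)=2-\mathrm{tr}\,(F^j_*|H_1(S)),\qquad n\ge\max(j,n_0).
\end{equation}
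Choose $j\ge1$ so that $F^j$ fixes the finite set $S\setminus V_{n_0}$ pointwise and all eigenvalues of $F^j_*$ have arguments very close to $0$. Their moduli have product $1$, hence sum at least $2\gamma$. The trace is an integer, so it is at least $2\gamma$, and $b_n(j)\le2-2\gamma$.

If $\gamma>0$, then $\gamma=1$ and $F^j$ fixes no hole. Hence $S\setminus V_{n_0}$ is empty and $V_{n_0}=M=\T^2$. Since $n_0$ can be taken arbitrarily large, (\ref{nofix}) contradicts Lemma \ref{torus}. Thus $S$ is a sphere. By (\ref{count}), $V_n$ has exactly two fixed holes and no other hole of period at most $n$. Collapsing the other circles of $\partial\hat V_n$ to points, we get a closed annulus $\A_n$. On it $F$ is isotopic to the identity, preserves the measure $\mu/\mu(V_n)$ of full support, and has no point of period at most $n$.

{\em Step 2. The twist.} The set $A$ contains a loop that is essential in $\A_{n_0}$. Otherwise some lift of $F$ to the universal cover of the open annulus would preserve a copy of $A$, of finite area. This lift would have a recurrent point, and hence a fixed point by Brouwer's theorem on plane homeomorphisms.

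So there is an essential closed annulus $B\subset A$, with coordinates $(\theta,y)$, $\theta\in\R/\Z$, in which $\mu=d\theta\wedge dy$. It separates the two fixed points of $F$ in $S$. These points therefore lie in the two different fixed holes of $V_n$, and $B$ is essential in every $\A_n$.

Let $h_t(\theta,y)=(\theta+t\beta(y),y)$, where $\beta$ is a bump function of integral $1$, and extend $h_t$ by the identity outside $B$. Its mean rotation number on $\A_n$ is $\pm t/\mu(V_n)$. Hence that of $h_{t_n}F$ lies in $\frac1n\Z$ for some $t_n\in[0,\mu(M)/n]$. By Theorem \ref{franks}, $h_{t_n}F$ has an orbit of period at most $n$ in $\A_n$. Since $F$ has none, this orbit meets $B$. On $A$ we have $h_tF=(h_tf)^m$. So the maps $h_{t_n}f$, which converge to $f$, have periodic points in $B$. This contradicts G4. \qed

\section{Saddles with homoclinic points}

We begin with an estimate in the plane. By a {\em line} we mean a smoothly embedded copy $\sigma$ of $\R$ that agrees with the $x$-axis outside a compact set, oriented from left to right. Its {\em area} is $\int_\sigma y\,dx$. The flow of a Hamiltonian $G_t$ is given by $\dot x=\partial_yG_t$, $\dot y=-\partial_xG_t$.

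\begin{thm}[Chaperon \cite{Chaperon91}, Sikorav \cite{Sikorav87}]\label{selector}
Let $\sigma$ be a line of area $a$. Let $G$ be smooth with compact support on $[0,T]\times\R^2$, and let $\psi_t$ be its flow. There is a Lipschitz function $w(t,x)$, equal to $0$ for $x\ll0$ and to $a$ for $x\gg0$, such that for almost every $(t,x)$
$$(x,\partial_xw)\in\psi_t(\sigma),\qquad \partial_tw=-G_t(x,\partial_xw).$$
\end{thm}

This is the minimax solution, or graph selector, of the Hamilton--Jacobi equation. It is a critical value of a generating function in finitely many variables; see \cite{PPS03,Roos19} for expositions. The theorem is usually stated when $\sigma$ is a graph. Any line can be deformed to a graph, and its area can be kept constant by adding a bump far to the right. Such a deformation is induced by a compactly supported Hamiltonian. We may therefore extend $G$ to $t\ge-1$ so that $\psi_{-1}(\sigma)$ is a graph, which gives the form above.

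\begin{lem}\label{drain}
In Theorem \ref{selector}, suppose that $G\ge0$, that every $\psi_t(\sigma)$ lies in $\{y\ge0\}$, and that $G_t\ge\frac12$ on $\psi_t(\sigma)\cap[-\delta,\delta]^2$ for all $t\in[0,T]$. Then $a\ge\min(\delta^2,T/4)$.
\end{lem}

\noindent{\em Proof}: Almost everywhere $\partial_xw\ge0$ and $\partial_tw\le0$. In particular $0\le w\le a$. Assume $a<\delta^2$. For almost every $t$, the set where $\partial_xw>\delta$ has measure less than $\delta$, and almost everywhere on the rest of $[-\delta,\delta]$ we have $\partial_tw\le-\frac12$. Therefore
$$T\delta/2\le\int_{-\delta}^{\delta}\bigl(w(0,x)-w(T,x)\bigr)\,dx\le2\delta a,$$
and $a\ge T/4$. \qed

\begin{lem}\label{closing}
Let $f\in\G$. If a saddle $q$ has a homoclinic point, then $K_q\subset\cper$.
\end{lem}

\noindent{\em Proof}: Let $L$ be an unstable branch of $q$ containing a homoclinic point. Let $k$ be the least period of $L$ and put $F=f^k$; this map preserves all four branches. By G1, only countably many points of $L$ lie on the stable manifold of the orbit of $q$. Let $z$ be any other point of $L$. By G3 it suffices to prove that $z\in\cper$.

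{\em Step 1. Thin rectangles.} Choose a homoclinic point $b\in L$ so that the arc $e\subset L$ from $b$ to $F(b)$ contains $z$. Then $z$ is the only point of its orbit in $e$. Take coordinates near $e$ in which $\mu=dx\wedge dy$, the point $z$ is the origin, and a slightly longer arc of $L$ lies on the $x$-axis.

Let $I\subset L$ be a short arc around $b$ that misses the orbit of $z$. By the inclination lemma, subarcs of $F^n(I)$ converge in the $C^1$ sense to the longer arc, and they are disjoint from it for large $n$. After a half turn of the coordinates if necessary, infinitely many of them lie in $\{y>0\}$. This gives closed curvilinear rectangles $R\subset\{y\ge0\}$ shrinking to $e$. Each has bottom $e$, two sides in $W^s(q)$, and a top $e'\subset L$ that misses the orbit of $z$.

{\em Step 2. A disk of small area.} Let $u\subset W^u(q)$ be a compact arc whose interior contains $q$ and $e$. Let $s_0\subset W^s(q)$ be a compact arc around $q$, and put $s_N=F^{-N}(s_0)$. Let $C_N$ be the component of $M\setminus(u\cup s_N)$ containing the points just above $z$. These sets decrease; put $C=\bigcap_NC_N$. We claim that $\mu(C\cap R)=0$ for every thin enough $R$.

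We may assume $\mu(C)>0$, and we take $\mu(R)<\mu(C)$. By Poincar\'e recurrence there is $m>0$ with $F^m(C)\cap C\ne\emptyset$, so large that $F^m(u)\supset e'$. The connected set $F^m(C_{N+m})$ misses $F^m(u)\cup s_N$, which contains $u\cup s_N$. It meets $C_N$, so it lies in $C_N$. Hence $F^m(C)\subset C$. For large $N$ the same connected set misses $\partial R$, and its area exceeds $\mu(R)$, so it misses $R$. Thus $C\cap R$ lies in the null set $C\setminus F^m(C)$, as claimed.

Fix such an $R$, with interior disjoint from $u$. After shifting the index $N$, we may assume that $s_0$ contains both sides of $R$. By transversality, $s_N$ meets the interior of $R$ in finitely many arcs. An arc that stops inside $R$ separates nothing, and we ignore it. The others, which we call {\em chords}, have both ends at homoclinic points on $e\cup e'$. They cut $R$ into closed disks. Let $D_N$ be the disk containing $z$. Up to a null set it lies in $C_N\cap R$, so
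\begin{equation}\label{small}
\mu(D_N)\to0\quad\text{as }N\to\infty.
\end{equation}

{\em Step 3. A positive perturbation.} Suppose that $z\notin\cper$. Then $z$ is in the closure of none of the sets
$$\mathrm{Per}(f),\qquad e',\qquad\bigcup_{j\ge0}f^j(s_0),\qquad\bigcup_{j\ge1}f^{-j}(e\cup e').$$
Choose a coordinate square $B=[-2\delta,2\delta]^2$ that misses these four closures. Let $H\ge0$ be a smooth function supported in $B$ and equal to $1$ on $[-\delta,\delta]^2$. Let $h_t$ be its flow, and put $g_t=fh_t^{-1}$. By the choice of $B$, the point $q$ is a saddle of $g_t$, with $s_0$ in its stable manifold and $e\cup e'$ in its unstable manifold. By G4 there is $T>0$ such that no homoclinic orbit of $g_t$ meets $B$ for $0\le t\le T$. Now use (\ref{small}) to fix $N\ge1$ with
$$\mu(D_N)<\min(\delta^2,T/4).$$

The isotopy $\phi_t=g_t^{-kN}f^{kN}$ starts at the identity and carries $s_N$ into the stable manifold of $q$ for $g_t$. Differentiating the product $g_t^{-kN}=(h_tf^{-1})^{kN}$ shows that $\phi_t$ is generated by the Hamiltonian
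\begin{equation}\label{positive}
\tilde H_t=\sum_{j=0}^{kN-1}H\circ g_t^j\ \ge\ H.
\end{equation}
So we need no control of the later returns to $B$, since they all contribute with the same sign.

A point whose forward $g_t$-orbit avoids $B$ is fixed by $\phi_t$. This applies to every point of $\phi_t(s_N)\cap\partial R$, for such a point either lies in $s_0$ or is homoclinic for $g_t$. As $\phi_t$ is injective, it never carries an interior point of a chord to $\partial R$. Hence these points stay in the interior of $R$ for $0\le t\le T$.

{\em Step 4. The contradiction.} The $f$-orbits of the ends of the chords avoid $B$. So on a fixed neighborhood of these ends, $\tilde H_t=0$ and $\phi_t$ is the identity. The remaining parts of the chords sweep out a compact subset of the interior of $R$. Let $\chi\ge0$ be a smooth function supported in the interior of $R$ and equal to $1$ near this subset. Put $G_t=\chi\tilde H_t$, and regard $G_t$ and $H$ as functions on $\R^2$. The flow $\psi_t$ of $G_t$ agrees with $\phi_t$ on the chords and is the identity off the interior of $R$.

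No chord ends in $B$, so the segment $e_0=(-2\delta,2\delta)\times\{0\}$ is part of $\partial D_N$. On the moving chords we have $G_t\ge H$ by (\ref{positive}), and on $\partial R\setminus e_0$ we have $G_t=H=0$. Therefore
$$G_t\ge H\quad\text{on }\psi_t(\partial D_N\setminus e_0),\qquad0\le t\le T.$$
Form a line $\sigma$ from the $x$-axis by replacing $e_0$ with an arc that runs through the interior of $D_N$, close to $\partial D_N\setminus e_0$. If it is close enough, then by compactness $G_t\ge H-\frac12$ on $\psi_t(\sigma)$ for all $t\in[0,T]$. All hypotheses of Lemma \ref{drain} now hold. But the area of $\sigma$ is at most $\mu(D_N)<\min(\delta^2,T/4)$, a contradiction. \qed

\section{Saddles without homoclinic points}

The method of this section, first entries of branches and intersection numbers, goes back to Oliveira \cite{Oliveira87}. The idea of playing an irrational rotation number against the genus appears in \cite{KLN15}. Le Calvez \& Sambarino \cite{LS22} prove much more than the next lemma, but the weak form that we need has a short proof.

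\begin{lem}\label{handle}
Let $f\in\G$, let $V$ be a regular domain, and let $q\in V$ be a saddle without homoclinic points. Then $K_q\subset V$, and every component of $V\setminus K_q$ has smaller genus than $V$.
\end{lem}

\noindent{\em Proof}: Let $F$ be a positive iterate of $f$ preserving $V$, each branch of $q$ and each circle of $\partial\hat V$. The branches lie in $V$, and by G3 they have a common closure $\hat K$ in $\hat V$. Take a point $c\ne q$ of $\hat K$, and a closed disk or half disk neighborhood $B$ of $c$ in $\hat V$ with $q\notin B$.

For a branch $L$, let $L_j$ be the arc running along $L$ from $q$ to the first point in $F^j(B)$. Then $L_j=F^j(L_0)$. So these arcs strictly increase with $j$ if $L$ is unstable, and strictly decrease if $L$ is stable. Consequently,
\begin{equation}\label{entry}
\begin{array}{ll}
L\text{ unstable:}&L_0\text{ meets }F^j(B)\text{ exactly when }j\le0,\\
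L\text{ stable:}&L_1\text{ meets }F^j(B)\text{ exactly when }j\ge1.
\end{array}
\end{equation}

Suppose that $K_q\not\subset V$. Then we can take $c$ on a circle of $\partial\hat V$. By Theorem \ref{mather} the rotation number there is irrational, so both half orbits of $c$ accumulate on the same infinite minimal set. For any $\ell$ we can thus find distinct points $a_0,b_0,\ldots,a_\ell,b_\ell$, in this cyclic order, with each $a_i$ of the form $F^j(c)$, $j\le0$, and each $b_i$ of the form $F^j(c)$, $j\ge1$. Take $B$ so small that the corresponding images of $B$ are disjoint. Let $E^u$ be the union of an unstable arc $L_0\setminus\{q\}$ and the images at the $a_i$. Let $E^s$ be the union of a stable arc $L_1\setminus\{q\}$ and the images at the $b_i$. By (\ref{entry}) and the absence of homoclinic points, $E^u$ and $E^s$ are path connected and disjoint.

Cap the boundary circles of $\hat V$ with round disks. For $0\le i<\ell$, join $a_i$ to $a_{i+1}$ in $E^u$, and join $b_i$ to $b_\ell$ in $E^s$. Close these paths by straight segments in the cap, to get loops $\alpha_i$ and $\beta_i$. Their intersection numbers are $\alpha_i\cdot\beta_j=\pm\delta_{ij}$. So the $\alpha_i$ are independent in homology, which is impossible for large $\ell$. Hence $K_q\subset V$.

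Next take $c$ on a branch, and $B\subset V$ with $B\cap F(B)=\emptyset$. The two unstable arcs $L_0$, joined inside $B$, form a loop. The two stable arcs $L_1$, joined inside $F(B)$, form another. By (\ref{entry}) these loops meet only at $q$, where they cross. For small $B$ they lie in any given neighborhood of $K_q$. In particular they can be made disjoint from a compact core of any given component of $V\setminus K_q$. So $V$ has larger genus than that component. \qed

\section{Proof of Theorem \ref{main}}

First let $f\in\G$. Part (a) follows from Lemma \ref{dense} with $V=M$, together with G3.

Suppose that (b) fails for $U$ and $p$. Then some regular domain, namely a component of $M\setminus K_p$, meets $U$ without containing it. Among all regular domains with this property choose one, $V$, of least genus. By Lemma \ref{dense}, $U$ meets $W^s(q)$ for a saddle $q\in V$. Since $U$ is open and has no periodic point, Lemma \ref{closing} shows that $q$ has no homoclinic point. By Lemma \ref{handle}, $K_q$ is a compact subset of $V$. The connected set $U$ meets $\partial V$, so it meets a component of $V\setminus K_q$. This component is a regular domain, it does not contain $U$, and it has smaller genus than $V$. This contradiction proves (b) for $f\in\G$.

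It remains to treat finite $r$. Smooth maps are dense in $\Diff^r_\mu(M)$ (Zehnder \cite{Zehnder77}), so $\G$ is dense there. Fix a countable basis of open disks in $M$. Saddles, and compact arcs of their invariant manifolds, persist under $C^1$ perturbations. Hence, for each basis disk, the maps for which it meets both a stable and an unstable manifold form an open set. This set contains $\G$, and so (a) holds on a residual set.

For (b), cover the set of all pairs $(f,p)$, with $p$ a saddle of $f$, by the graphs of countably many continuations $g\mapsto p(g)$, each defined on an open set of maps. Fix one continuation and two basis disks $U'\subset U$. Let $\mathcal O$ be the set of $g$ for which $W^s(p(g))$ meets $U$. Let $\mathcal O'\subset\mathcal O$ be the subset where, in addition, $W^s(p(g))$ meets $U'$ or $U$ contains a saddle. Both sets are open. By G2 and the case already proved, $\mathcal O'\supset\mathcal O\cap\G$. So $\mathcal O\setminus\mathcal O'$ is nowhere dense.

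If (b) fails for $f$, a saddle $p$ and a connected open set $U_0$, then $U_0$ meets $\partial K_p$. Choose a basis disk $U\subset U_0$ around a point of $\partial K_p$, and a basis disk $U'\subset U\setminus K_p$. Then $f$ lies in one of the countably many sets $\mathcal O\setminus\mathcal O'$. Hence (b) also holds on a residual set. \qed

\section{Remarks on Poincar\'e's conjectures}

Le Calvez \& Sambarino \cite[Theorem 1]{LS22} proved that, for generic $f\in\Diff^r_\mu(M)$, every saddle has a transversal homoclinic point. We have not used this. Combined with the lemmas above, it gives another proof of the closing lemma of \cite{AI16,CPZ21,EH21}, without periodic Floer homology or Seiberg--Witten theory.

\begin{cor}
For $1\le r\le\infty$, a generic $f\in\Diff^r_\mu(M)$ has a dense set of periodic points.
\end{cor}

\noindent{\em Proof}: Let $f\in\G$ satisfy the conclusion of \cite{LS22}. By Lemma \ref{closing}, $\cper$ contains every stable manifold, so it equals $M$ by Lemma \ref{dense}. By G2 the saddles of $f$ are dense. Such maps are dense in every $\Diff^r_\mu(M)$, and having a saddle in a given basis disk is an open condition. \qed

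\medskip

On the sphere \cite{LS22} is not needed, because the two loops at the end of the proof of Lemma \ref{handle} cannot exist there.

The second conjecture of Poincar\'e discussed in \cite{Xia06} asks for homoclinic points on every arc of every branch. Our argument does not reach it. The proof of Lemma \ref{closing} produces a homoclinic orbit that passes near $z$, but this orbit need not meet a prescribed short arc of $L$ through $z$.

\end{document}
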